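\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Beyond $\beta=1$]{Beyond $\beta=1$:\\ Permutons from reduced pipe dreams via Toeplitz determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morales, Panova, Petrov, and Yeliussizov found the limiting permuton of random pipe dreams with Grothendieck parameter $\beta=1$, where the tiles are independent. Their law of large numbers is equivalent to a statement about pipe dreams in a square. We extend this statement to every $\beta\ge0$, including uniformly random reduced pipe dreams ($\beta=0$). The permuton and the free energy are explicit, and for $\beta=0$ they are given by Bessel functions.

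We also show that the constant in Stanley's question on maximal principal specializations of Schubert polynomials lies between $0.2963$ and $0.3081$. The previous bounds were $0.2932$ and $0.3774$. In particular, layered permutations are not asymptotically optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A story of long-range interactions}

Schubert and Grothendieck polynomials are partition functions of pipe dreams in which a repeated crossing of two pipes has weight $\beta$. For $\beta=1$ the tiles are independent. In this case Morales, Panova, Petrov, and Yeliussizov \cite[Theorem~1.5]{MPPY} found the limiting permuton and the fluctuations around it. Defant \cite{Def} treated other shapes, and Tikhonov \cite{Tik} found the permuton of a $q$-deformation. Both extensions keep the tiles independent.

For $\beta\ne1$ the weight of a tile depends on the whole past of two pipes. The case of greatest interest is $\beta=0$, which gives reduced pipe dreams and Schubert polynomials. Anderson, Panova, and Petrov \cite{APP} studied it by simulation. They point out that the model becomes local once the pipes are colored, but that the growing number of colors obstructs the analysis.

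We carry out this analysis on a cylinder with $N$ columns and $N$ colors. The top eigenvalue of the transfer matrix is encoded by Toeplitz determinants, and a maximum principle lets us send $N\to\infty$. This gives the permuton in a square for every $\beta$, and an upper bound for the number of pipe dreams in a staircase. A separate construction from sorting networks gives a lower bound. The permuton in the staircase for $\beta<1$ remains open; see Section~\ref{sec:open}.

\subsection{Pipe dreams and permutations}

Tile the $n\times n$ square by crosses and bumps, and let $D$ be the set of crosses. Rows are numbered downwards and columns rightwards. Labels $1,\dots,n$ enter through the left side from top to bottom, and $n+1,\dots,2n$ enter through the bottom from left to right. At a bump, the left label goes up and the bottom label goes right. At a cross, the larger label goes up and the smaller goes right. A cross is \emph{real} if its left label is smaller than its bottom label.

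Read the outgoing labels along the top and then down the right side. This gives the Demazure product $w(D)\in S_{2n}$, whose length $\ell(w(D))$ is the number of real crosses. The \emph{excess} is $\ex(D)=|D|-\ell(w(D))$, and $D$ is \emph{reduced} if $\ex(D)=0$. For $t>0$ and $\beta\ge0$, put
\begin{equation}\label{eq:measure}
\Prob(D)=Z_n^{-1}\,t^{|D|}\beta^{\ex(D)},\qquad \mathbf w=w(D),
\end{equation}
with $0^0=1$. In the staircase $\{i+j\le n\}$, the same weights give $w\in S_n$ a probability proportional to $\mathfrak G_w^\beta(t,\dots,t)$. We describe a permutation by its rank function $r_w(x,y)=\#\{j\le y: w(j)\le x\}$.

\subsection{Asymptotics of random permutations}

For $0\le\beta\le1$, define
\begin{equation}\label{eq:m}
\m(\xi;q)=\sum_{k\ge0}\frac{q^k}{k!^2}\prod_{j=0}^{k-1}(\xi^2+\beta^2j^2),
\qquad \eta=\frac{\log(1+\beta t)}{\beta}.
\end{equation}
Expressions at $\beta=0$ are understood as limits. We will see that $1/\m(\xi;1)$ is the characteristic function of a symmetric random variable $B$. Let $F$ be its distribution function. For $\beta=0$ we have $\E e^{\mathrm i\xi B}=1/I_0(2\xi)$, with $I_0$ the modified Bessel function. For $X,Y\ge0$, set
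\begin{equation}\label{eq:g}
\g(X,Y)=\inf_{b\in\mathbb R}\bigl\{X\,(1-F(b+\eta))+Y\,F(b)\bigr\}.
\end{equation}
Set $\g(X,Y)=\min(X,Y)$ if $\beta>1$ or if an argument is negative. For $x,y\in[0,2]$, let
\begin{equation}\label{eq:r}
\mathsf r(x,y)=(x-1)_++(y-1)_++\g\bigl(x\wedge1-(y-1)_+,\ y\wedge1-(x-1)_+\bigr).
\end{equation}
On $[0,1]^2$ this is simply $\g(x,y)$.

\begin{theorem}\label{thm:main}
Fix $t>0$ and $\beta\ge0$.
\begin{enumerate}
\item The permutations $\mathbf w$ converge in probability to the permuton with rank function $\mathsf r$. That is, for every $\varepsilon>0$,
\[
\Prob\Bigl(\sup_{x,y\in[0,2]}\bigl|n^{-1}r_{\mathbf w}(nx,ny)-\mathsf r(x,y)\bigr|>\varepsilon\Bigr)\to0 .
\]
If $\beta\ne1$, this probability is at most $e^{-cn^2}$ for some $c>0$ and all large $n$.
\item The limit $f(\beta,t)=\lim n^{-2}\log Z_n$ exists. It equals $\log(1+\beta t)$ for $\beta\ge1$, and
\begin{equation}\label{eq:f}
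f(\beta,t)=\frac{\beta\eta}2+\E\arcsinh\frac{\sinh(\beta(\eta+B)/2)}{\beta},\qquad 0\le\beta\le1 .
\end{equation}
\item If $\beta\le1$, then $n^{-2}\ell(\mathbf w)\to\Prob(|B-B'|<\eta)$ in probability, where $B'$ is an independent copy of $B$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk:one}
Let $\beta=1$ and $p=t/(1+t)$. Then $\m(\xi;1)=\sinh(\pi\xi)/(\pi\xi)$ and $F(b)=1/(1+e^{-b})$, so
\[
\g(X,Y)=p^{-1}\bigl(2\sqrt{(1-p)XY}-(1-p)(X+Y)\bigr)\qquad\text{for }\ 1-p\le Y/X\le(1-p)^{-1},
\]
and $\g=\min(X,Y)$ otherwise. The first part of \cite[Theorem~1.5]{MPPY} says that the scaled rank function in the staircase tends to $\max(x+y-1,\g(x,y))$. By Lemma~\ref{lem:rank} and the translation invariance of independent tiles, this is equivalent to the case $\beta=1$ of Theorem~\ref{thm:main}(1). We take that case from \cite{MPPY}. The case $\beta>1$ is easy, and the main work is for $0\le\beta<1$.
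\end{remark}

\subsection{Maxima of principal specializations}

Let $u_n(\beta)$ and $v_n(\beta)$ be the maximum and the sum of $\mathfrak G_w^\beta(1,\dots,1)$ over $w\in S_n$. They differ by a factor of at most $n!$. Stanley \cite{St17} asked about the limit
\[
c(0)=\lim_{n\to\infty}n^{-2}\log_2u_n(0).
\]
Setiabrata \cite{Set} recently proved that it exists, and records the best known bounds as
\[
0.2932\ldots\le c(0)\le0.3774\ldots
\]
The upper bound comes from alternating sign matrices \cite{MPPY}. The lower bound is the exact growth rate for layered permutations \cite{MPP}. These are asymptotically optimal for $\beta=1$ \cite[Theorem~1.14]{MPPY}; for their study at general $\beta$, see \cite{PP}. For $\beta=0$ they fail to be exactly optimal at $n=17$, but were still expected to give the correct growth rate \cite{APP}. They do not.

\begin{theorem}\label{thm:stanley}
With $\operatorname{Si}$ the sine integral, we have
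\[
0.2963<c(0)\le\frac1{\pi\log2}\int_0^\infty\frac{\operatorname{Si}(\xi)}{\xi\,I_0(2\xi)^2}\,d\xi=0.30808\ldots
\]
More generally, $\limsup n^{-2}\log v_n(\beta)\le f(\beta,1)/2$ for all $\beta\in[0,1]$.
\end{theorem}

The last bound is sharp at $\beta=1$. For every $\beta<1$ it improves the upper bound of \cite[Section~6.5]{MPPY}.

\subsection{Outline}

Section~\ref{sec:lpp} expresses rank functions through last passage percolation. Section~\ref{sec:toeplitz} solves the model on a cylinder, and Section~\ref{sec:asymp} computes the asymptotics of the solution. We prove Theorem~\ref{thm:main} in Section~\ref{sec:limit} and Theorem~\ref{thm:stanley} in Section~\ref{sec:max}. Section~\ref{sec:open} lists open problems.

\section{From pipe dreams to last passage percolation}\label{sec:lpp}

\subsection{Height functions}

Identify the tile $(i,j)$ with $[i-1,i]\times[j-1,j]$. Every unit edge carries a label. Let $h_x$ be the function on lattice points which vanishes at $(0,0)$ and counts edges with label $\le x$ along any path going down and right. At the corners of a tile,
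\begin{equation}\label{eq:rule}
h_x(\mathrm{NE})=\begin{cases}h_x(\mathrm{SW})&\text{at a bump},\\ \max\bigl(h_x(\mathrm{NW}),\,h_x(\mathrm{SE})-1\bigr)&\text{at a cross}.\end{cases}
\end{equation}
This rule is also used in \cite{Set}.

A \emph{chain} is a sequence of bumps, each strictly north and strictly east of the previous one. Let $G(R)$ be the length of a longest chain in a rectangle $R$. If $R$ has a side of negative length, let $G(R)$ be that length. For independent tiles, $G$ was studied by Sepp\"al\"ainen \cite{Sep}. The next lemma is a form of the antidiagonal description of pipe dreams \cite{KM}.

\begin{lemma}\label{lem:rank}
For integers $0\le x,y\le2n$,
\[
r_{w(D)}(x,y)=(x-n)_++(y-n)_++G\bigl([(y-n)_+,x\wedge n]\times[(x-n)_+,y\wedge n]\bigr).
\]
The restriction of $D$ to the staircase has rank function $\max\bigl(x+y-n,\,G([0,x]\times[0,y])\bigr)$.
\end{lemma}

\begin{proof}
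Fix the southwest corner of a rectangle, and view $G$ as a function of its northeast corner. Then $G(\mathrm{NE})=G(\mathrm{SW})+1$ at a bump, and $G(\mathrm{NE})=\max(G(\mathrm{NW}),G(\mathrm{SE}))$ at a cross. Consider
\[
(i,j)\mapsto i+(x-n)_++G\bigl([i,x\wedge n]\times[(x-n)_+,j]\bigr).
\]
Where a side is nonpositive, this function equals $i+j$ or $x$. Hence it obeys \eqref{eq:rule} everywhere. It agrees with $h_x$ on the left and bottom sides, so it equals $h_x$. On the other two sides $h_x$ is the rank function.

For $x\le n$, the function $\max(h_x,x+i+j-n)$ also obeys \eqref{eq:rule}. It equals $h_x$ on the left side and $x$ on the line $i+j=n$. So it is the height function of the staircase.
\end{proof}

\subsection{Inversions of permutons}

A permuton on $[0,T]^2$ is a measure $\Pi$ with Lebesgue marginals. Its rank function is $r(x,y)=\Pi([0,x]\times[0,y])$, and its mass of inversions is $\inv\Pi=\int(x-r)\,d\Pi$. This mass is weakly continuous. If the permutations $w$, scaled by $1/n$, converge to $\Pi$, then $n^{-2}\ell(w)\to\inv\Pi$.

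For two permutons, Fubini's theorem gives $\int r\,d\Pi'=\int(T-x-y+r')\,d\Pi=\int r'd\Pi$. Therefore
\begin{equation}\label{eq:inv}
\inv\Pi-\inv\Pi'=\int(r'-r)\,d(\Pi+\Pi').
\end{equation}

A \emph{shape} is a concave, $1$-homogeneous function $g$ on $\mathbb R_{\ge0}^2$ with $0\le g(X,Y)\le\min(X,Y)$. For $s\in[0,1]$, put
\[
A(s)=\sup_{Y\ge0}\bigl(g(1,Y)-sY\bigr),\qquad \nu(s)=1-s-A(s).
\]
We call $\nu$ the \emph{flux}. It determines the shape, because $g(X,Y)=\min_s(XA(s)+Ys)$.

\begin{lemma}\label{lem:lines}
For any shape $g$, formula \eqref{eq:r} with $g$ in place of $\g$ defines a permuton $\Pi_g$, and $\inv\Pi_g=2\int_0^1\nu$.
\end{lemma}

\begin{proof}
Join $(1,0)$ to $(A(0),0)$ by a segment, and continue along $(A(s),s)$ to $(0,1)$. Parametrize this convex curve by $\theta$, with velocity $(-a_\theta,b_\theta)$. Then $\int a_\theta\,d\theta=\int b_\theta\,d\theta=1$, and $b_\theta/a_\theta$ is nondecreasing. Hence
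\begin{equation}\label{eq:crofton}
g(X,Y)=\int\min(Xa_\theta,Yb_\theta)\,d\theta .
\end{equation}
Consider the lines $\{(i,j):a_\theta i+b_\theta j=c\}$ which meet the unit square, with the measure $dc\,d\theta$. Their entry points and their exit points are uniform. By \eqref{eq:crofton}, the mass of lines passing northwest of both the entry point $x$ and the exit point $y$ is \eqref{eq:r}. Two lines form an inversion exactly when they meet in the square. Thus
\[
\inv\Pi_g=\iint_{\theta<\theta'}(a_\theta b_{\theta'}-a_{\theta'}b_\theta)\,d\theta\,d\theta'=1-2\int_0^1A=2\int_0^1\nu.\qedhere
\]
\end{proof}

\subsection{Stationary pipe dreams}

Length is subadditive under the Demazure product. So if a pipe dream is cut by horizontal and vertical lines into pieces $D_j$, then
\begin{equation}\label{eq:super}
\ex(D)\ge\sum\nolimits_j\ex(D_j).
\end{equation}

Let $\mu$ be a translation invariant law on tilings of $\mathbb Z^2$. Let $\ent(\mu)$ be its entropy per tile and $\mathsf d(\mu)$ its density of crosses. With $D_N$ the restriction to an $N\times N$ box, put $\mathsf e(\mu)=\lim N^{-2}\E_\mu\ex(D_N)$. By \eqref{eq:super}, this limit exists and is a supremum. All three quantities are averages over the ergodic components of $\mu$; for the entropy, see \cite[Chapter~15]{Geo}.

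\begin{lemma}\label{lem:shape}
If $\mu$ is ergodic, there is a shape $g_\mu$ such that $N^{-1}\max_R|G(R)-g_\mu(X,Y)|\to0$ in probability. The maximum is over rectangles $R$ in the $N\times N$ box, of height $X$ and width $Y$. The flux of $g_\mu$ satisfies
\begin{equation}\label{eq:area}
2\int_0^1\nu_\mu=\mathsf d(\mu)-\mathsf e(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Chains can be concatenated, so Kingman's theorem gives a limit in each rational direction. Moving a side of $R$ by one changes $G(R)$ by at most one. Hence the limit is translation invariant, and so it is constant. The same Lipschitz property reduces uniformity to finitely many rectangles. The limit is homogeneous and superadditive, hence concave. Lemmas~\ref{lem:rank} and~\ref{lem:lines} now give $N^{-2}\ell(w(D_N))\to2\int\nu_\mu$, which is \eqref{eq:area}.
\end{proof}

\section{From the colored vertex model to Toeplitz determinants}\label{sec:toeplitz}

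\subsection{The twisted transfer matrix}

Let $\mathsf S$ be the operator which sorts two adjacent labels into decreasing order. These operators satisfy the $0$-Hecke relations. A tile in which the cross has weight $\zeta-1$ acts by $\check R(\zeta)=1+(\zeta-1)\mathsf S$. We have $\check R(x)\check R(y)=\check R(xy)$ and the Yang--Baxter equation \cite{FK}
\[
\check R_1(x)\check R_2(xy)\check R_1(y)=\check R_2(y)\check R_1(xy)\check R_2(x).
\]

Close a row of $N$ tiles into a ring by gluing its ends along a \emph{seam}. Let the bottom labels be an arrangement of $1,\dots,N$. Fix $\kappa_1,\dots,\kappa_N>0$ with product $1$, and give weight $\kappa_c$ to a label $c\in\{1,\dots,N\}$ on the seam. This defines an $N!\times N!$ transfer matrix $\T(\zeta)$. We write
\[
\rho_k=\kappa_{k+1}/\kappa_k,\qquad 1\le k<N.
\]
These ratios determine $\kappa$.

The tiles and the bottom labels determine the seam label. This is clear if the row has a bump. If it has none, the seam label must be $1$, and the arrangement is unchanged. Hence $\T(\zeta)$ is a polynomial in $\zeta-1$ with nonnegative coefficients and leading term $\kappa_1(\zeta-1)^N$.

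By the Yang--Baxter equation, the matrices $\T(\zeta)$ commute. For $\zeta>1$ they are irreducible. Indeed, rows with at most one cross allow us to rotate the ring and to move a label past a larger right neighbor. So the label $1$ can be moved anywhere, and induction handles the others.

There is therefore a common positive eigenvector. Its eigenvalue has the form
\[
\Lambda(\zeta)=\kappa_1(\zeta-1)^N+H(\zeta),
\]
where $H$ has degree less than $N$ and nonnegative coefficients in $\zeta-1$. These coefficients are continuous in $\kappa$. Since $\T(1)^N=1$, we have $\Lambda(1)=1$.

\subsection{Determinantal structure}

Integrating over a small circle around $1$, define
\[
\mathcal L(P)=\oint\frac{P(z)\,\Lambda(z)}{(z-1)^N}\frac{dz}{2\pi\mathrm iz},\qquad
\tau_k^m=\det\bigl[\mathcal L(z^{m+i-j})\bigr]_{i,j=1}^k .
\]

The next identity is a degenerate case of the quantum--classical duality for spin chains \cite{GZZ,BLZZ}. Related Toeplitz minors appear in the quantum cohomology and $K$-theory of flag varieties \cite{Rie,IIM}, and in the study of alcove walks \cite{LT}. We give a direct proof.

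\begin{proposition}\label{prop:toeplitz}
For $0\le k\le N$ we have $\tau_k^0=\kappa_1\cdots\kappa_k$.
\end{proposition}

\begin{proof}
Give column $j$ a parameter $y_j$, so that its tile acts by $\check R(\zeta/y_j)$. The matrices $\T(\zeta)$ still commute. Consider
\begin{align}
\mathcal X&=\sum_{|I|=k}\ \prod_{i\in I}\T(y_i)\prod_{i\in I,\,j\notin I}\frac{y_j}{y_i-y_j}\notag\\
&=\frac{(y_1\cdots y_N)^k}{k!}\oint\!\cdots\!\oint\prod_{a\ne b}(z_a-z_b)\prod_{a=1}^k\frac{\T(z_a)\,z_a^{-k}\,dz_a}{2\pi\mathrm i\prod_j(z_a-y_j)},\label{eq:X}
\end{align}
where the contours enclose the $y_j$ but not $0$. When all $y_j=1$, Andr\'eief's identity shows that $\mathcal X$ acts on the positive eigenvector by $\tau_k^0$. So it suffices to show that $\mathcal X$ is the scalar $\kappa_1\cdots\kappa_k$.

Since $\check R(1)=1$, the row with parameter $y_i$ can be reconnected to column $i$. Then $\prod_{i\in I}\T(y_i)$ is a diagram of $N$ lines on the cylinder, in which the lines of $I$ wind once to the right. Two lines of $I$ cross twice. These crossings cancel by the Yang--Baxter equation and $\check R(x)\check R(1/x)=1$, since the twist commutes with $\check R$. There remain one passage through the seam for each $i\in I$, and one crossing for each pair $i\in I$, $j\notin I$, with line $i$ entering from the left. Together with its scalar factor, this crossing acts by
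\[
\mathsf S+\frac{y_j}{y_i-y_j}.
\]
So $\mathcal X$ is homogeneous of degree $0$ in $y$, and its only possible poles are at $y_i=y_j$. By \eqref{eq:X} it has no such poles. Hence it is constant.

Apply $\mathcal X$ to an arrangement $\sigma$, and let $y_i/y_j\to\infty$ whenever $\sigma_i<\sigma_j$. If $\sigma_i<\sigma_j$, the crossing becomes $\mathsf S$ and keeps both labels on their lines. Otherwise it becomes $\mathsf S-1$ and gives zero. Only the term $I=\sigma^{-1}\{1,\dots,k\}$ survives, and it equals $\kappa_1\cdots\kappa_k\,\sigma$.
\end{proof}

We have $\tau_0^m=1$, and the same residue calculation gives $\tau_N^m=\Lambda(1)^N=1$. The Desnanot--Jacobi identity reads
\begin{equation}\label{eq:DJ}
(\tau_k^m)^2=\tau_k^{m+1}\tau_k^{m-1}+\tau_{k+1}^m\tau_{k-1}^m .
\end{equation}

\begin{lemma}\label{lem:pos}
We have $\tau_k^m\ge\tau_k^0>0$ for all integers $m\ge0$ and $0\le k\le N$.
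\end{lemma}

\begin{proof}
If all $\kappa_c=1$, then $\zeta^{-N}\T(\zeta)$ is stochastic and $\Lambda=\zeta^N$. By the Jacobi--Trudi formula, $\tau_k^m$ is then the Schur function $s_{(m^k)}(1^N)$. This is a polynomial in $m$ of degree $k(N-k)$, positive for $m\ge0$.

For any $\kappa$, the determinant $\tau_k^m$ is a polynomial in $m$. Substituting $z_a=1+s_a/m$ in its $k$-fold integral shows that its leading term depends only on $\Lambda(1)=1$. So the set of $\kappa$ for which all $\tau_k^m$ with $m\ge0$ are positive is nonempty and open. On this set, for $0<k<N$, the sequence $m\mapsto\tau_k^m$ is unbounded, and it is log-concave by \eqref{eq:DJ}. Hence it is nondecreasing, and $\tau_k^m\ge\kappa_1\cdots\kappa_k$. So the set is also closed, and it contains every $\kappa$.
\end{proof}

\subsection{A three-term recurrence}

Define $\lambda_k>0$ by $\lambda_1\cdots\lambda_k=\tau_k^1/\tau_k^0$. Then $\lambda_1\ge1$ and $\lambda_1\cdots\lambda_N=1$. Let $K_{[i,j]}(\zeta)$ be the monomer--dimer partition function of the path $i,\dots,j$ with weights
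\[
a_k=\zeta-\lambda_k\ \text{ for a monomer at }k,\qquad d_k=\rho_k\lambda_{k+1}\zeta\ \text{ for a dimer at }\{k,k+1\}.
\]
An empty path has partition function $1$.

\begin{proposition}\label{prop:rec}
We have $K_{[1,N]}=(\zeta-1)^N$ and $H=\kappa_1\lambda_1K_{[2,N]}$.
\end{proposition}

\begin{proof}
Let $\Phi_k$ be the monic polynomial of degree $k$ with $\mathcal L(z^{-j}\Phi_k)=0$ for $0\le j<k$. It is unique because $\tau_k^0\ne0$. In particular, $\Phi_N=(z-1)^N$. Cramer's rule gives $\Phi_k(0)=(-1)^k\lambda_1\cdots\lambda_k$ and $\mathcal L(z^{-k}\Phi_k)=\kappa_{k+1}$.

For $k\ge1$, the quotient $(\Phi_{k+1}-(z-\lambda_{k+1})\Phi_k)/z$ is a polynomial of degree less than $k$. It satisfies the orthogonality relations of $\Phi_{k-1}$, so it is a multiple of $\Phi_{k-1}$. Pairing with $z^{1-k}$ identifies the multiple:
\begin{equation}\label{eq:three}
\Phi_{k+1}=(z-\lambda_{k+1})\Phi_k+\rho_k\lambda_{k+1}z\,\Phi_{k-1}.
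\end{equation}
Thus $\Phi_k=K_{[1,k]}$.

Next put $\Phi_k^*(\zeta)=\mathcal L\bigl(z\,\frac{\Phi_k(\zeta)-\Phi_k(z)}{\zeta-z}\bigr)$. These polynomials also obey \eqref{eq:three} for $k\ge1$, because the discrepancy is $\mathcal L(\Phi_{k+1}+\lambda_{k+1}\Phi_k)=0$. We have $\Phi_0^*=0$, $\Phi_1^*=\kappa_1\lambda_1$, and $\Phi_N^*=(\zeta-1)^N\mathcal L(z/(\zeta-z))=H$.
\end{proof}

Comparing the coefficients of $\zeta^{N-1}$ and of $\zeta$ in $K_{[1,N]}$, with $\rho_0=\rho_N=0$, we get
\begin{equation}\label{eq:trace}
\sum_{k=1}^N(1-\rho_{k-1})\lambda_k=\sum_{k=1}^N(1-\rho_k)\lambda_k^{-1}=N .
\end{equation}

\subsection{A maximum principle}

From now on we fix $\beta_0<1$ and $\phi\in C^2[0,1]$, and take
\begin{equation}\label{eq:twist}
\rho_k=\beta^2q(k/N),\qquad q=e^{\varepsilon\phi},\qquad 0<\beta\le\beta_0 .
\end{equation}
The choice $\varepsilon=0$ will reproduce the weights \eqref{eq:measure}. Varying $\varepsilon$ will detect the flux.

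\begin{lemma}\label{lem:mono}
There is $\varepsilon_0>0$, depending only on $\beta_0$ and $\phi$, such that $\lambda_1\ge\dots\ge\lambda_N$ for $|\varepsilon|\le\varepsilon_0$.
\end{lemma}

\begin{proof}
Take $\varepsilon_0$ so small that $q\ge\frac12$ and $\beta_0^2q<1$. Put $\rho_{k,m}=\tau_{k+1}^m\tau_{k-1}^m/(\tau_k^m)^2$ for $0<k<N$, and $\rho_{0,m}=\rho_{N,m}=0$. Then $\rho_{k,0}=\rho_k$ and $\lambda_{k+1}/\lambda_k=\rho_{k,1}/\rho_{k,0}$. Let $\Theta(\rho)=-\log(1-\rho)$, and let $\Delta_k,\Delta_m$ denote second differences. By \eqref{eq:DJ},
\begin{equation}\label{eq:Y}
\Delta_m\log\rho_{k,m}+\Delta_k\Theta(\rho_{k,m})=0,\qquad m\ge1,\quad 0<k<N .
\end{equation}

Suppose $\bar\rho$ satisfies \eqref{eq:Y} with $\le$ in place of $=$, and is nonnegative at $k=0,N$. We claim that
\[
V(m)=\sum_{0<k<N}(\log\rho_{k,m}-\log\bar\rho_{k,m})_+
\]
is convex. Put $\theta_k=\Theta(\rho_{k,m})-\Theta(\bar\rho_{k,m})$. Then $\Delta_mV\ge-\sum_{k:\theta_k>0}\Delta_k\theta_k$. On each maximal interval where $\theta_k>0$, the sum of $\Delta_k\theta_k$ telescopes to a negative number. This proves the claim.

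First let $\bar\rho$ be the solution for $\kappa\equiv1$. By the hook-content formula it is
\[
\bar\rho_{k,m}=\frac{k(N-k)}{(m+k)(m+N-k)} .
\]
Here $V(0)=0$, and $V(m)\to0$ because the leading terms of $\tau_k^m$ do not depend on $\kappa$. So $V\equiv0$, and $\rho_{k,m}\le N^2/(4m^2)$.

Now let $M=\lceil2N/\beta\rceil$ and $\bar\rho_{k,m}=\beta^2q(k/N)e^{-m^2/M^2}$. Then $\Delta_m\log\bar\rho\le-2\beta^2/(9N^2)$. Also $|\Delta_k\Theta(\bar\rho)|\le C|\varepsilon|\beta^2/N^2$, with $C=C(\beta_0,\phi)$. So the claim applies for small $\varepsilon_0$. We have $V(0)=0$, and $V(M)=0$ because $\rho_{k,M}\le\beta^2/16$. Hence $\rho_{k,1}\le\bar\rho_{k,1}\le\rho_{k,0}$.
\end{proof}

\section{Asymptotics of the top eigenvalue}\label{sec:asymp}

\subsection{The limit of many colors}

Put
\[
L(x;q)=\arcsinh\frac{\sinh(\beta x/2)}{\beta\sqrt q},\qquad
\tilde L(x;q)=\log\Bigl(\cosh\tfrac{\beta x}2+\sqrt{\cosh^2\tfrac{\beta x}2-\beta^2q}\Bigr).
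\]
Differentiation shows that both functions solve $\partial_x^2u+(1-\beta^2q)\partial_q(q\partial_qu)=0$. The Fourier transform of this equation is
\begin{equation}\label{eq:ode}
(1-\beta^2q)\,\partial_q(q\,\partial_q\hat u)=\xi^2\hat u .
\end{equation}
Its solutions analytic at $q=0$ are the multiples of $\m(\xi;q)$.

Call a pair $(b,q)$ of functions on $(0,1)$ \emph{admissible} if $b$ is nondecreasing and
\begin{equation}\label{eq:adm}
\int_0^1e^{\mathrm i\xi b(s)}\,\m(\xi;q(s))\,ds=1\qquad\text{for all }\xi\in\mathbb R .
\end{equation}
For such a pair, set
\[
\mathcal F(b,q)=\frac{\beta\eta}2+\int_0^1\Bigl(L(\eta+b(s);q(s))+(s-\tfrac12)\log q(s)\Bigr)ds .
\]

\begin{proposition}\label{prop:limit}
Assume \eqref{eq:twist} with $|\varepsilon|\le\varepsilon_0$. Every sequence $N\to\infty$ has a subsequence along which $N^{-1}\log\Lambda(1+\beta t)\to\mathcal F(b,q)$ for some admissible pair $(b,q)$.
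\end{proposition}

\begin{proof}
Constants in this proof may depend on everything except $N$. Write $\lambda_k=e^{-\beta b_k}$. The $b_k$ are nondecreasing and sum to zero. By \eqref{eq:trace}, $\sum e^{\beta|b_k|}\le CN$. Hence their total variation is $O(\log N)$. Along a subsequence, $b_{\lceil sN\rceil}$ converges in $L^1$ to a nondecreasing function $b(s)$.

\emph{Step 1: admissibility.} Fix $\sigma=e^{\beta x}$ and put $R_k=-\Phi_k(-\sigma)/\Phi_{k-1}(-\sigma)$. By \eqref{eq:three},
\[
R_k=\sigma+\lambda_k-\rho_{k-1}\lambda_k\sigma/R_{k-1}.
\]
By induction, $\sigma+(1-\rho_{k-1})\lambda_k\le R_k\le\sigma+\lambda_k$. Let $R_k^*$ be the larger fixed point of the map $R_{k-1}\mapsto R_k$. It lies between $\max(\sigma,\lambda_k)$ and $\sigma+\lambda_k$, so
\[
|R_k-R_k^*|\le\rho_{k-1}|R_{k-1}-R_k^*| .
\]
The errors $e_k=|R_k/R_k^*-1|$ are bounded, and therefore $e_k\le\rho_{k-1}e_{k-1}+C|\log(R_k^*/R_{k-1}^*)|$. Since the $\rho_k$ are bounded away from $1$, we get $\sum e_k=O(\log N)$.

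We have $\prod R_k=(1+\sigma)^N$ and $\log R_k^*=\frac\beta2(x-b_k)+\tilde L(x+b_k;\rho_{k-1}/\beta^2)$. In the limit this gives
\[
\int_0^1\tilde L(x+b(s);q(s))\,ds=\tilde L(x;0),\qquad x\in\mathbb R .
\]
Differentiate twice in $x$ and take Fourier transforms. The function $\partial_x^2\tilde L$ decays exponentially in $x$ and is analytic at $q=0$. By \eqref{eq:ode}, its transform is $\m(\xi;q)$ times the transform of $\frac{\beta^2}4\cosh^{-2}(\beta x/2)$. The latter has no real zeros, so \eqref{eq:adm} follows.

\emph{Step 2: removing signs.} Let $\zeta=1+\beta t=e^{\beta\eta}$. The leading term of $H$ gives $H\ge\kappa_1\lambda_1(\zeta-1)^{N-1}$. Hence $H\le\Lambda\le\zeta H$, and $\gamma=K_{[1,N]}/K_{[2,N]}$ lies in $[0,\zeta-1]$.

The monomer weights $a_k$ are nondecreasing, and $a_N\ge\zeta-1$. Choose an even $j$ with $0\le j<N$ such that $a_k\le0$ for $k\le j$ and $a_k\ge0$ for $k\ge j+2$. Euler's identity for continuants states that
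\[
K_{[1,j]}K_{[2,N]}-K_{[2,j]}K_{[1,N]}=(-1)^jd_1\cdots d_j\,K_{[j+2,N]},
\]
where $K_{[2,0]}=0$. It follows that
\begin{equation}\label{eq:ratio}
H=\kappa_1\lambda_1\,d_1\cdots d_j\,K_{[j+2,N]}\big/\tilde K_{[1,j]} .
\end{equation}
Here $\tilde K$ has the same dimer weights, and monomer weights $|a_1|+\gamma,|a_2|,\dots,|a_j|$. All weights in \eqref{eq:ratio} are nonnegative.

\emph{Step 3: evaluation.} Put $q_k=q(k/N)$, $p_k=\beta\sqrt{q_k\lambda_k\zeta}$, and $L_k=L(\eta+b_k;q_k)$. Then $a_k=2p_k\sinh L_k$. The sequence $L_k$ has size and total variation $O(\log N)$. Take a factor $p_k$ out of each site. The dimer weights become $d_k/(p_kp_{k+1})$. The absolute values of their logarithms sum to $O(\log N)$, so we may replace them by $1$.

Each of the two remaining partition functions equals $\exp(\sum|L_k|+o(N))$, with the sum over its sites. For the upper bound, note that the matrix $\bigl(\begin{smallmatrix}2\sinh y&1\\1&0\end{smallmatrix}\bigr)$ has norm $e^y$ for $y\ge0$, and that $\gamma$ costs a bounded factor. For the lower bound, place a monomer at $N$ if parity requires it, and cut the rest into blocks of even length $l\approx\sqrt N$. A block on which $|L_k|\ge y$ contributes at least $\cosh((l+1)y)/\cosh y\ge e^{ly}/2$. The total loss in the exponent is $O(\sqrt N\log N)$.

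Now \eqref{eq:ratio} gives $\log H=\log\kappa_1+\sum_k(\log p_k+L_k)+o(N)$. Finally, $\log\kappa_1=-\sum_k(1-k/N)\log\rho_k$ and $\sum\log\lambda_k=0$, which yields the limit $\mathcal F(b,q)$.
\end{proof}

Letting $\xi\to0$ in \eqref{eq:adm} shows that admissible pairs satisfy $\int b^2\le C$ and $\int b=0$, uniformly in $\beta\le\beta_0$. Also $|L(x;q)|\le|x|/(2\sqrt q)$. By Helly's theorem we obtain the following.

\begin{lemma}\label{lem:zero}
Fix $q$, and let $(b_\beta,q)$ be admissible for a sequence $\beta\to0$. Along a subsequence, these pairs converge to an admissible pair for $\beta=0$, and the values of $\mathcal F$ converge to its value.
\end{lemma}

Take $q\equiv1$. We see that $F$ exists for all $\beta\in[0,1)$, that the admissible $b$ is its quantile function, and that $\mathcal F(b,1)$ is the right side of \eqref{eq:f}. We denote this number by $f$; it is continuous at $\beta=0$. Since $\m(\xi;1)\ge I_0(2\xi)$, the function $F$ is real analytic, and hence strictly increasing.

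\subsection{The first variation}

Define $\nu_*(s)=F(\eta+F^{-1}(s))-s$. By \eqref{eq:g}, a shape with flux $\nu_*$ must equal $\g$.

\begin{proposition}\label{prop:var}
Let $0\le\beta<1$, and let $(b_\varepsilon,e^{\varepsilon\phi})$ be admissible. As $\varepsilon\to0$,
\[
\mathcal F(b_\varepsilon,e^{\varepsilon\phi})=f-\varepsilon\int_0^1\nu_*\phi+o(\varepsilon).
\]
\end{proposition}

\begin{proof}
Write $\partial_xL(x;q)=\frac\beta2+\int_{\mathbb R}e^{\mathrm i\xi x}\,\mathsf k(\xi;q)\,d\xi$. For $\beta=0$ we have $\mathsf k=K_0(2\sqrt q|\xi|)/\pi$, with $K_0$ the Bessel function. For $\beta>0$ and $q$ near $1$, the function $\partial_xL-\frac\beta2$ is analytic and decays exponentially in the strip $|\operatorname{Im}x|\le1$. In both cases $\mathsf k$ is integrable and is $O(e^{-|\xi|})$ at infinity.

Both $\mathsf k$ and $\m$ solve \eqref{eq:ode}, so $q(\m\,\partial_q\mathsf k-\mathsf k\,\partial_q\m)$ does not depend on $q$. The function $q\partial_qL$ is monotone in $x$ and tends to $-\frac12\operatorname{sgn}x$ as $q\to0$. Thus $q\partial_q\mathsf k\to-\frac1{2\pi}$ and $\mathsf k=O(|\log q|)$, whence
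\begin{equation}\label{eq:wronski}
q(\m\,\partial_q\mathsf k-\mathsf k\,\partial_q\m)=-\tfrac1{2\pi}.
\end{equation}

We compare $L$ with a function whose integral is fixed by \eqref{eq:adm}, namely
\[
\chi(x;q)=\frac{\beta x}2+\int_{\mathbb R}\frac{\sin\xi x}{\xi}\,\mathsf k(\xi;1)\,\frac{\m(\xi;q)}{\m(\xi;1)}\,d\xi .
\]
To control the integral, put $v=q\partial_q\log\m$. The coefficients in \eqref{eq:m} are nonnegative, so $v$ is nonnegative and nondecreasing in $q$. By \eqref{eq:ode}, $q\partial_qv+v^2=\xi^2q/(1-\beta^2q)$, and therefore $v\le C|\xi|$. So for $q$ near $1$ the integral converges, and its first two derivatives in $\log q$ are bounded uniformly in $x$. The same bounds hold for $L$.

At $q=1$ we have $\chi=L$, and \eqref{eq:wronski} gives
\[
q\partial_q(L-\chi)=-\frac1{2\pi}\int_{\mathbb R}\frac{\sin\xi x}{\xi\,\m(\xi;1)}\,d\xi=\frac12-F(x).
\]
Hence $L=\chi+(\frac12-F(x))\log q+O(\log^2q)$, uniformly in $x$. By \eqref{eq:adm},
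\begin{equation}\label{eq:chi}
\frac{\beta\eta}2+\int_0^1\chi(\eta+b(s);q(s))\,ds=\beta\eta+\int_{\mathbb R}\frac{\sin\xi\eta}{\xi}\,\frac{\mathsf k(\xi;1)}{\m(\xi;1)}\,d\xi .
\end{equation}
The right side does not depend on the pair, so it equals $f$. Therefore
\[
\mathcal F(b_\varepsilon,e^{\varepsilon\phi})=f-\varepsilon\int_0^1\bigl(F(\eta+b_\varepsilon(s))-s\bigr)\phi(s)\,ds+O(\varepsilon^2).
\]
By \eqref{eq:adm}, the law of $b_\varepsilon$ tends to that of $B$. Since $b_\varepsilon$ is monotone, $b_\varepsilon\to F^{-1}$ pointwise.
\end{proof}

For $\beta=0$ we have $\frac d{d\xi}\frac{K_0(2\xi)}{I_0(2\xi)}=-\frac1{\xi I_0(2\xi)^2}$. Integrating \eqref{eq:chi} by parts gives
\begin{equation}\label{eq:bessel}
f=\frac2\pi\int_0^\infty\frac{\operatorname{Si}(t\xi)}{\xi\,I_0(2\xi)^2}\,d\xi .
\end{equation}

\section{Limit behavior of random permutations}\label{sec:limit}

In the first two subsections we assume $0\le\beta<1$.

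\subsection{Comparing the square with the cylinder}

\begin{lemma}\label{lem:lower}
We have $\liminf N^{-2}\log Z_N\ge f$.
\end{lemma}

\begin{proof}
Let $\beta>0$ and $q\equiv1$, so that $\kappa_c=\beta^{2c-N-1}$. A row with seam label $c$ turns a word $(c,\sigma)$ into $(\sigma',c)$. Counting inversions, we see that it has $\ell(\sigma')-\ell(\sigma)+N+1-2c$ real crosses. So $\T(1+\beta t)$ is diagonally conjugate to the matrix which gives weight $t$ to each real cross and $\beta t$ to every other cross.

Cut $N$ rows of the cylinder along the seam, and let $D$ be the resulting square. It acts on its incoming labels as a product of $\ell(w(D))$ sorting operators. So it has at most $\ell(w(D))$ real crosses, and its weight is at most $t^{|D|}\beta^{\ex(D)}$. The bottom labels and $D$ determine all labels. Hence $\Lambda^N\le Z_N$, and Proposition~\ref{prop:limit} applies.

Deleting the crosses which are not real shows that $Z_N(\beta)\le(1+\beta t)^{N^2}Z_N(0)$. Letting $\beta\to0$ gives the case $\beta=0$.
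\end{proof}

For a translation invariant $\mu$, put
\[
\mathcal P(\mu)=\ent(\mu)+\mathsf d(\mu)\log t+\mathsf e(\mu)\log\beta,\qquad\text{with }0\cdot\log0=0 .
\]

\begin{proposition}\label{prop:rigid}
If $\mu$ is ergodic, then $\mathcal P(\mu)\le f$. Equality implies $\nu_\mu=\nu_*$ and $g_\mu=\g$.
\end{proposition}

\begin{proof}
First let $\beta>0$, and use the twist \eqref{eq:twist}. Fix $\delta>0$. Call an $N\times N$ tiling \emph{good} if its density of crosses is within $\delta$ of $\mathsf d(\mu)$, and $|G-g_\mu|\le\delta N$ on all its subrectangles. The $\mu$-probability of being good tends to $1$. So there are at least $\exp(N^2(\ent(\mu)-o(1)))$ good tilings.

Stack arbitrary good tilings into a cylinder of height $M$, and fix the bottom labels. Let $n_k$ be the number of rows whose seam label is at most $k$. Since $\prod\kappa_c=1$, the seam has total weight
\begin{equation}\label{eq:seam}
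\prod_{k=1}^{N-1}\rho_k^{\,kM/N-n_k}.
\end{equation}

We bound $n_k$ from below. Define $h_k$ on the universal cover, with value $0$ at the bottom of the seam. Its value at the top of the seam is $-n_k$. Trace \eqref{eq:rule} backwards from there, following the term which attains the maximum. The path cannot go left forever, since $h_k$ drops by $k$ in each period. So it reaches the bottom, say $Y$ columns to the left of the seam, where $h_k\le N-kY/N$. If it passes through $G'$ bumps, then $h_k$ grows by $M-G'$ along it. Hence
\[
n_k\ge M-G'+kY/N-N .
\]
These bumps form a chain, which visits at most $(M+Y)/N+2$ good squares. By superadditivity of $g_\mu$, we have $G'\le g_\mu(M,Y)+\delta(M+Y+2N)$. For $k\ge\delta N$, use $g_\mu(M,Y)\le MA(s)+Ys$ with $s=k/N-\delta$. This gives
\[
n_k\ge M\bigl(1-A(k/N-\delta)-\delta\bigr)-3N .
\]
For $k<\delta N$ we use $n_k\ge0$.

Since $\rho_k<1$, these estimates bound \eqref{eq:seam} from below. The total weight of all stacks is at most $C_N\Lambda^M$. Let $M\to\infty$, then $N\to\infty$, and then $\delta\to0$. Using \eqref{eq:area}, we get
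\[
\liminf_{N\to\infty}\frac{\log\Lambda(1+\beta t)}N\ge\ent(\mu)+\mathsf d(\mu)\log(\beta t)-\int_0^1\nu_\mu\log(\beta^2q)=\mathcal P(\mu)-\varepsilon\int_0^1\nu_\mu\phi .
\]
By Proposition~\ref{prop:limit}, the right side is at most $\mathcal F(b,q)$ for some admissible pair.

This conclusion also holds for $\beta=0$. Indeed, we may assume $\mathsf e(\mu)=0$. Then $\mathcal P(\mu)$ does not depend on $\beta$. Neither does $\varepsilon_0$, so Lemma~\ref{lem:zero} applies.

Taking $\varepsilon=0$ gives $\mathcal P(\mu)\le f$. If equality holds, Proposition~\ref{prop:var} gives $\varepsilon\int(\nu_\mu-\nu_*)\phi\ge o(\varepsilon)$ for both signs of $\varepsilon$. Since $\phi$ is arbitrary, $\nu_\mu=\nu_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $\beta<1$}

Let $\mathcal E_n$ be events of probability $e^{-o(n^2)}$ along some sequence of $n$. Let $\mathbb Q_n$ be the law \eqref{eq:measure} conditioned on $\mathcal E_n$. We show that along a subsequence, $n^{-2}\log Z_n\to f$ and the scaled rank function tends to $\mathsf r$ in $\mathbb Q_n$-probability. Taking $\mathcal E_n$ to be the whole space then proves part (2). Taking $\mathcal E_n$ to be the event in part (1) gives a contradiction, which proves the bound $e^{-cn^2}$.

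\emph{Step 1: the local limit.} Pass to a subsequence along which the tiling seen from a uniformly chosen tile converges to a translation invariant law $\mu$, and $n^{-2}\E_{\mathbb Q_n}\ex(D)\to e'$. By \eqref{eq:super}, $e'\ge\mathsf e(\mu)$. By subadditivity and concavity, the Shannon entropy $\operatorname{Ent}(\mathbb Q_n)$ is at most $n^2(\ent(\mu)+o(1))$. We also have the identity
\[
\log\bigl(Z_n\Prob(\mathcal E_n)\bigr)=\operatorname{Ent}(\mathbb Q_n)+\E_{\mathbb Q_n}\bigl(|D|\log t+\ex(D)\log\beta\bigr).
\]
Lemma~\ref{lem:lower} and Proposition~\ref{prop:rigid} now give
\[
f-o(1)\le n^{-2}\log Z_n\le\mathcal P(\mu)+(e'-\mathsf e(\mu))\log\beta+o(1)\le f+o(1).
\]
So $n^{-2}\log Z_n\to f$ and $e'=\mathsf e(\mu)$, and almost every ergodic component of $\mu$ has shape $\g$. In particular, $\g$ is a shape. By \eqref{eq:area} and Lemma~\ref{lem:lines},
\begin{equation}\label{eq:length}
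n^{-2}\E_{\mathbb Q_n}\ell(\mathbf w)\to\inv\Pi_\g .
\end{equation}

\emph{Step 2: long chains exist.} Let $R$ be a rectangle inside the open unit square, with rational sides $X,Y>0$. Take a large $N$ with $NX,NY\in\mathbb Z$. Define the \emph{deficit} of an $NX\times NY$ block to be $(N\g(X,Y)-G)_+$. By Lemma~\ref{lem:shape}, its $\mu$-expectation is $N\varepsilon_N$ with $\varepsilon_N\to0$. So the expected deficits of all such blocks in the square sum to $n^2N(\varepsilon_N+o(1))$.

Place $\lfloor n/N\rfloor$ blocks corner to corner along the southwest--northeast diagonal of $nR$. Shift this string by each integer vector in $[0,\delta n]^2$. A given block is used $O(\delta n/N)$ times. Hence some shift has expected total deficit at most $Cn(\varepsilon_N+o(1))/\delta$. Concatenating chains, we obtain
\[
\limsup_{n\to\infty}\E_{\mathbb Q_n}\bigl(\g(X,Y)-G(nR)/n\bigr)_+\le C(\delta+\varepsilon_N/\delta).
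\]
Let $N\to\infty$ and then $\delta\to0$. By Lemma~\ref{lem:rank}, any limit in law of the scaled rank functions is a random function $r\ge\mathsf r$.

\emph{Step 3: there are no longer chains.} By \eqref{eq:inv} and \eqref{eq:length}, we have $r=\mathsf r$ on the support of $\Pi_\g$ almost surely. In Lemma~\ref{lem:lines} we may take $a_\theta=F'(\theta+\eta)$ and $b_\theta=F'(\theta)$. The ratio $a_\theta/b_\theta$ is monotone and meromorphic, hence continuous. So its values fill an interval.

Take a point $(x,y)$, and let $X,Y$ be the arguments of $\g$ in \eqref{eq:r}. If $X,Y>0$ and $Y/X$ lies in this interval, then $(x,y)$ is in the support of $\Pi_\g$. Otherwise \eqref{eq:crofton} gives $\g(X,Y)=\min(X,Y)$, and so $\mathsf r(x,y)=\min(x,y)\ge r(x,y)$. Thus $r=\mathsf r$ everywhere.

Part (3) follows from Lemma~\ref{lem:lines}, since $2\int\nu_*=2\int(F(b+\eta)-F(b))\,dF(b)$. \qed

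\subsection{Proof of Theorem~\ref{thm:main} for $\beta\ge1$}

For $\beta=1$ we have $Z_n=(1+t)^{n^2}$. Part (1) is Remark~\ref{rmk:one}, and part (3) follows as above.

Let $\beta>1$, and write the weight of $D$ as $(\beta t)^{|D|}\beta^{-\ell(w(D))}$. If we force bumps on all tiles with $i+j$ divisible by $\lfloor\sqrt n\rfloor$, then $\ell(w(D))=O(n^{3/2})$. Hence
\[
(1+\beta t)^{n^2}e^{-O(n^{3/2})}\le Z_n\le(1+\beta t)^{n^2}.
\]
If $r_w(x,y)\le\min(x,y)-\varepsilon n$ for some integers $x,y$, then $\ell(w)\ge\varepsilon^2n^2$. Such tilings have total weight at most $\beta^{-\varepsilon^2n^2}(1+\beta t)^{n^2}$. This proves parts (1) and (2). \qed

The same argument shows that for $\beta>1$ the permuton in the staircase is the identity as well.

\section{Maximal principal specializations of Schubert polynomials}\label{sec:max}

\subsection{The upper bound}

Let $\beta\le1$ and $t=1$. Cut the staircase into $N\times N$ squares and $O(nN)$ leftover tiles. By \eqref{eq:super}, $v_n(\beta)\le2^{O(nN)}Z_N^{\,n^2/(2N^2)}$. Letting $n\to\infty$ and then $N\to\infty$ gives
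\[
\limsup n^{-2}\log v_n(\beta)\le f(\beta,1)/2 .
\]
By \eqref{eq:bessel}, $f(0,1)=0.42709\ldots$ This proves the upper bounds in Theorem~\ref{thm:stanley}.

\subsection{A family of lower bounds}

Call $\psi:[0,1]\to\mathbb R_{\ge0}$ a \emph{profile} if it vanishes exactly at $0$ and $1$, the function $\psi^2$ has a Lipschitz derivative, and $(\psi^2)''\ge-2$ almost everywhere.

\begin{theorem}\label{thm:profile}
For every profile $\psi$,
\[
\liminf_{n\to\infty}\frac{\log v_n(0)}{n^2}\ge\mathcal I(\psi):=\frac4\pi\int_0^1\psi(u)\Bigl(2+\log\frac u{8\psi(u)}\Bigr)du .
\]
\end{theorem}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:stanley}]
Take $\psi^2=u^2/8$ on $[0,\frac23]$ and $\psi^2=(1-u)(u-\frac12)$ on $[\frac23,1]$. The values and derivatives agree at $\frac23$, so $\psi$ is a profile. The integral over $[0,\frac23]$ is $\frac{\sqrt2}{18}(2-\frac32\log2)>0.07544$. With $u=(3+x)/4$, the integral over $[\frac23,1]$ is
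\[
\frac1{16}\int_{-1/3}^1\sqrt{1-x^2}\,\Bigl[\bigl(2-\log\tfrac83\bigr)+\log\bigl(1+\tfrac x3\bigr)-\tfrac12\log(1-x^2)\Bigr]dx
>\frac{1.1337+0.0828+0.1578}{16}.
\]
The three numbers bound the three terms in order. Hence $\mathcal I(\psi)>0.2054>0.2963\log2$.
\end{proof}

To prove Theorem~\ref{thm:profile}, we glue pieces of sorting networks into an almost reduced word and then delete a few letters. Setiabrata \cite{Set} also glues and deletes, using copies of small pipe dreams to build a rescaled one. Here we change the macroscopic geometry.

\subsection{Timed words and trajectories}

A \emph{timed word} is a finite set $\omega$ of letters $(a,\theta)\in\mathbb Z\times\mathbb R$, read in order of the time $\theta$. We call $a$ the \emph{level} of the letter. On words with $l$ letters, let $\Vol$ be $1/l!$ times the product of counting and Lebesgue measures. It is a product measure over disjoint regions, and the words in a region of area $S$ have total volume $e^S$.

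Macdonald's identity \cite[(6.11)]{Mac} states that $\mathfrak S_w(1,\dots,1)$ is the sum of $a_1\cdots a_l/l!$ over the reduced words of $w$. Thus
\begin{equation}\label{eq:mac}
v_n(0)=\int\prod_{(a,\theta)\in\omega}\frac an\ d\Vol(\omega),\qquad\text{over reduced }\omega\subset\{1,\dots,n-1\}\times[0,n].
\end{equation}

A \emph{walk} is an integer-valued function of time with finitely many unit jumps. Its \emph{cost} is its number of jumps. It \emph{avoids} $\omega$ if its closed graph contains no letter. We need two facts.
\begin{itemize}
\item[(W1)] A walk avoiding $\omega$ crosses one wire of the wiring diagram at each jump, and none in between. So its cost is at least the number of wires separating its endpoints.
\item[(W2)] Let $w\in S_n$ be the Demazure product of $\omega$. For integers $0\le x,y\le n$, some walk from $x$ to $y$ stays in $[0,n]$, avoids $\omega$, and has cost $\gamma(y)=x+y-2r_w(x,y)$.
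\end{itemize}
Fact (W2) follows by induction. By \eqref{eq:rule}, appending a letter of level $a$ replaces $\gamma(a)$ by $1+\min(\gamma(a-1),\gamma(a+1))$.

Given a profile $\psi$, consider the solutions of $\ddot u=\frac{\pi^2}2(\psi^2)'(u)$ for $0\le\theta\le1$. Start them from $(u,\dot u)=(u,\pi\psi(u)\cos\varphi)$, with $(u,\varphi)$ uniform in $[0,1]\times[0,\pi]$. The density of $(u,\dot u)$ is a function of the conserved quantity $\pi^2\psi^2-\dot u^2$, so this law is stationary. Hence $(u(0),u(1))$ defines a permuton $\Pi^\psi$. Let $r^\psi$ be its rank function. The expected number of times a trajectory crosses a curve is the length of that curve in the norm
\[
\|(du,d\theta)\|_{\psi(u)},\qquad\text{where}\quad\|(u,\theta)\|_\alpha=\frac1\pi\int_0^\pi|u-\pi\alpha\theta\cos\varphi|\,d\varphi .
\]
For sorting networks this is the particle flux of \cite{Dau}. Note that
\begin{equation}\label{eq:norm}
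\max(|u|,2\alpha|\theta|)\le\|(u,\theta)\|_\alpha\le|u|+2\alpha|\theta| .
\end{equation}

\begin{lemma}\label{lem:sturm}
Every polygonal curve from $(x,0)$ to $(y,1)$ has length at least $x+y-2r^\psi(x,y)$. Moreover, $\inv\Pi^\psi=\frac4\pi\int_0^1\psi$.
\end{lemma}

\begin{proof}
The quantity $x+y-2r^\psi(x,y)$ is the mass of trajectories separating the endpoints, and each of them crosses the curve.

The difference $\delta$ of two trajectories solves $\ddot\delta=-c(\theta)\delta$ with $c\le\pi^2$. By Sturm's comparison theorem it has at most one zero in $(0,1)$, and this zero is simple. So the mass of inversions equals the mass of crossings. By stationarity, the latter is $\frac12\int\pi\psi(u)\,\E|\cos\varphi-\cos\varphi'|\,du$. The expectation equals $8/\pi^2$.
\end{proof}

\subsection{Bricks from sorting networks}

A sorting network is a reduced word for the longest element of $S_m$. Let $\psi_0(u)=\sqrt{u(1-u)}$. We use three known results.
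\begin{itemize}
\item There are $\binom m2!\big/\prod_{i<m}(2i-1)^{m-i}$ sorting networks \cite{St84}.
\item For a uniform network scaled to the unit square, the empirical distribution of the letters tends in probability to $\frac8\pi\psi_0(u)\,du\,d\theta$ \cite[Theorem~2]{AHRV}.
\item The empirical distribution of its wires tends in probability, in the uniform topology, to the law of the trajectories of $\psi_0$ \cite[Theorems~1 and~2]{Dau}. These trajectories are sine curves.
\end{itemize}
Assigning uniform ordered times to the letters does not affect either limit.

\begin{lemma}\label{lem:brick}
Let $1/\varepsilon$ be a large integer. There are positive integers $W,J$, with $\varepsilon W/4\in\mathbb Z$, for which the following holds. For every $\alpha>0$, put $T_\alpha=\pi J/(4\alpha W)$. Then there is a set $\mathcal B_\alpha$ of $J$-letter timed words in $\{1,\dots,W\}\times[0,T_\alpha]$, called \emph{bricks}, such that:
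\begin{enumerate}
\item $\log\Vol\mathcal B_\alpha\ge J(2-\log8\alpha-\varepsilon)$;
\item each brick has at most $3\varepsilon J$ letters in its first and last $\varepsilon W$ levels;
\item a walk which stays in the rectangle, avoids a brick, and has displacement $z$ costs at least $(1-\varepsilon)\|z\|_\alpha-\varepsilon^2\min(W,\alpha T_\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dilating time by $\alpha/\alpha'$ turns a solution for $\alpha$ into one for $\alpha'$. So one value of $\alpha$ suffices.

Choose $\delta$ small, then $K$ large, and then $W$ large. Consider timed sorting networks on $m=KW$ wires, with times in $[0,m]$. By the enumeration formula, their volume is $\exp(m^2(S+o(1)))$, where
\begin{equation}\label{eq:total}
S=\frac34-\frac{\log2}2=\int_0^1\frac{4\psi_0}\pi\,(2-\log8\psi_0)\,du .
\end{equation}
Cut $[0,m]^2$ into $K^2$ square cells. Call a cell \emph{inner} if its levels lie in $[\delta m,(1-\delta)m]$. Let $\alpha_C$ be the value of $\psi_0$ at the scaled center of a cell $C$.

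For two points of the unit square at displacement $z$ in a scaled inner cell, the mass of trajectories separating them is $(1+O_\delta(1/K))\|z\|_{\alpha_C}$. This holds because the accelerations are bounded and $\psi_0$ is smooth and positive there. Since trajectories are equicontinuous and have uniform marginals, the proportion of separating wires converges to this mass uniformly in the two points.

Hence, by the two limit theorems and (W1), a set of networks of at least half the total volume has the following properties in every inner cell $C$. The number of letters is $(1+O_\delta(1/K))\frac4\pi\alpha_CW^2$. A proportion of at most $3\varepsilon$ of them lies in the first and last $\varepsilon W$ levels. Every avoiding walk in $C$ costs at least $(1-\varepsilon/2)\|z\|_{\alpha_C}-o(W)$.

Let $\mathcal B_C$ be the set of restrictions of these networks to $C$. The other cells have area at most $3\delta m^2$. So the sum of $\log\Vol\mathcal B_C$ over inner cells is at least $m^2(S-4\delta)$. Comparing with a Riemann sum for \eqref{eq:total}, we find an inner cell with
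\[
\log\Vol\mathcal B_C\ge\tfrac4\pi\alpha_CW^2\,(2-\log8\alpha_C-\varepsilon/2).
\]
Fix the number $J$ of letters, which loses at most a polynomial factor. Then $\alpha=\pi J/(4W^2)=\alpha_C(1+O_\delta(1/K))$ has $T_\alpha=W$ and satisfies (1)--(3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}

Fix $\varepsilon,W,J$ as in Lemma~\ref{lem:brick}, and let $n\to\infty$. Cover the levels in $[\varepsilon n,(1-\varepsilon)n]$ by columns of $W$ levels, with consecutive columns sharing $\varepsilon W$ levels. In the column centered at level $un$, stack $\lfloor n/T_\alpha\rfloor$ arbitrary bricks from $\mathcal B_\alpha$, where $\alpha=\psi(u)$. Let $\omega$ be the union of all the bricks, and let $\Omega$ be the set of all such unions.

\emph{Step 1: there are many words.} To recover the bricks from $\omega$, we only need to assign each letter in an overlap to one of two columns. By (2) there are $O(\varepsilon n^2)$ such letters. The column at $un$ contains about $\frac4\pi\psi(u)Wn$ letters. So (1) gives
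\begin{equation}\label{eq:many}
\int_\Omega\prod_{(a,\theta)\in\omega}\frac an\ d\Vol\ge\exp\bigl(n^2(\mathcal I(\psi)-\varepsilon')\bigr)
\end{equation}
for large $n$, where $\varepsilon'\to0$ as $\varepsilon\to0$. By Lemma~\ref{lem:sturm}, every $\omega\in\Omega$ has at most $n^2(\inv\Pi^\psi+O(\varepsilon))$ letters.

\emph{Step 2: they are almost reduced.} Take the walk from $x$ to $y$ given by (W2). Its cost is at most $n$, and it avoids every brick. Discard a final time interval of bounded length, where the stacks may be incomplete. Cut the rest into \emph{stages}, each ending when the level has changed by $\varepsilon W/4$.

Consider a complete stage which starts at a level in $[\varepsilon n+W,(1-\varepsilon)n-W]$. Because of the overlaps, it stays in one column. Suppose it meets $k$ bricks of that column, and let $S$ be the sum of the $\alpha$-norms of the $k$ pieces. By \eqref{eq:norm}, $S\ge\varepsilon W/4$ and $S\ge2(k-2)\alpha T_\alpha$. So the additive errors in (3) sum to at most $9\varepsilon S$. By the triangle inequality, the stage costs at least $1-10\varepsilon$ times the norm of its displacement. For the last, incomplete stage this holds up to a bounded error.

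At the remaining levels we have $\psi=O(\sqrt\varepsilon)$. By \eqref{eq:norm}, the norms of the stages there exceed their costs by $O(\sqrt\varepsilon\,n)$ in total.

Apply Lemma~\ref{lem:sturm} to the scaled polygonal curve through the endpoints of the stages. We get $n^{-1}r_w(x,y)\le r^\psi(x/n,y/n)+O(\sqrt\varepsilon)$ for the Demazure product $w$ of $\omega$. By \eqref{eq:inv},
\[
\ell(w)\ge n^2\bigl(\inv\Pi^\psi-O(\sqrt\varepsilon)\bigr).
\]
So $\omega$ becomes reduced after deleting at most $\delta n^2$ letters, where $\delta=O(\sqrt\varepsilon)$.

\emph{Step 3: deletion is cheap.} By \eqref{eq:mac}, the left side of \eqref{eq:many} is at most
\[
v_n(0)\sum_{j\le\delta n^2}\frac{n^{2j}}{j!}\le v_n(0)\,(e/\delta)^{\delta n^2}.
\]
Letting $n\to\infty$ and then $\varepsilon\to0$ completes the proof. \qed

\section{Additional remarks and open problems}\label{sec:open}

\subsection{The staircase for $\beta<1$}

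We have not determined $c(0)$, and we have not proved convergence to a permuton in the staircase \cite[Conjecture~6.1]{APP}. Lemma~\ref{lem:rank} holds for every tiling, but for $\beta<1$ the restriction of \eqref{eq:measure} to the staircase is no longer the staircase measure. Our upper bound ignores the effect of the hypotenuse, and our lower bound uses only the local states of sorting networks. We do not expect either bound to be sharp. A version of Sections~\ref{sec:toeplitz} and~\ref{sec:asymp} for bumpless pipe dreams might close the gap.

\subsection{Typical and optimal permutations}

For $\beta\ne1$, Theorem~\ref{thm:main} shows that in the square every permutation of probability $e^{-o(n^2)}$ is close to the limiting permuton. In particular, the most likely permutation looks typical. For $\beta=1$ there is no concentration at this speed, since a whole antidiagonal of bumps has probability $e^{-O(n)}$. Compare \cite[Section~7.2]{MPPY}.

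\subsection{Fluctuations}

We have no analogue of the Tracy--Widom part of \cite[Theorem~1.5]{MPPY} for $\beta\ne1$. What is the order of the fluctuations of $r_{\mathbf w}$ for $\beta<1$? On which scale of $1-\beta$ does the order $n^{1/3}$ appear?

\end{document}
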